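\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\MM}{\mathbb M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\hm}{h_{\min}}

\begin{document}
\title[Pinch-off of a bubble]
{Finite-time pinch-off of a bubble in Stokes flow with surface tension and gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a gas bubble in a viscous liquid in three dimensions, moving under
surface tension and gravity in the Stokes regime. We prove that an axisymmetric
bubble with a sufficiently thin neck breaks at a finite time $T$. The neck
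becomes asymptotically cylindrical, and its radius vanishes like
$\sigma(T-t)/2\mu$, where $\sigma$ is the surface tension and $\mu$ the
viscosity. The profile curve stays bounded in $C^{1+\alpha}$ up to time $T$.
The initial shapes covered form an open set among the axisymmetric ones.
\end{abstract}
\maketitle

\section{Introduction and Main Results}
A gas bubble occupies a bounded domain in $\R^3$ with boundary $\Gamma(t)$, and a
viscous incompressible liquid fills the exterior domain $\Omega(t)$. If the
inertia of the liquid and the viscosity of the gas are neglected, the bubble
evolves according to
\begin{equation}\label{St}
\left\{
\begin{aligned}
-\mu\Delta u+\nabla p&=0&&\text{in }\Omega(t)\\
\dv u&=0&&\text{in }\Omega(t)\\
S(u,p)\nu&=(\sigma H-P(t)-\gamma_a x_3)\nu&&\text{on }\Gamma(t)\\
V&=(u|\nu)&&\text{on }\Gamma(t)\\
\textstyle\int_{\Gamma(t)}V&=0,\qquad \Gamma(0)=\Gamma_0 .
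\end{aligned}\right.
\end{equation}
Here $S(u,p)=2\mu Du-pI$ with $Du=\frac12(\nabla u+\nabla u^{\sf T})$. The
constants $\mu>0$, $\sigma>0$ and $\gamma_a\ge0$ are the viscosity, the surface
tension and the specific weight of the liquid. The unit normal $\nu$ points into
the liquid, $H=\dv_\Gamma\nu$, and $V$ is the normal velocity. The gas pressure
$P(t)$ is determined by the conservation of volume. At infinity we require
$u\in L_6$ and $\nabla u,p\in L_2$.

We use cylindrical coordinates $(r,\theta,z)$, $z=x_3$. \emph{Axisymmetric} means
invariant under rotations about the $z$-axis and under reflections in planes
containing it. Our initial surfaces lie near a dumbbell whose neck has radius
zero. To describe it, let $\Sigma$ be the two-sphere and let $X_*:\Sigma\to\R^3$
be a smooth axisymmetric map with the following properties.
\begin{itemize}
\item A band in $\Sigma$ has coordinates $(z,\theta)\in[-4,4]\times S^1$ in which
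$X_*=h_*(z)e_r+ze_3$. The rest of $\Sigma$ is mapped into $\{|z|>4\}$.
\item The function $h_*\ge0$ has at least one zero, and all its zeros lie in $(-1,1)$.
\item Away from the zeros of $h_*$, the map $X_*$ is an embedding.
\end{itemize}
An example is the surface $r^2=z^4(25-z^2)$. Fix a smooth axisymmetric vector
field $N$ along $X_*$ which is transversal, points outward, and equals $e_r$ on
the band. For a function $\eta$ on $\Sigma$ we set
$$X_\eta=X_*+\eta N,\qquad \Gamma_\eta=X_\eta(\Sigma),\qquad h=h_*+\eta\ \text{ on the band}.$$
Choose $\Lambda_0>0$ so small that the following holds whenever
$\|\eta\|_{C^1}\le2\Lambda_0$ and $h>0$: the map $X_\eta$ is an embedding, $N$ is
transversal to $\Gamma_\eta$, $h\ge c>0$ for $1\le|z|\le4$, and only the band
meets the slab $|z|\le3$. We write $\|\cdot\|_s$ for the norm of $C^s(\Sigma)$
and $\hm(t)=\min_z h(t,z)$ for the neck radius.

\begin{thm}\label{main}
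Let $1/2<\alpha<1$ and $0<\Lambda\le\Lambda_0$. There is $\eps>0$ with the
following property. If $\eta_0$ is smooth and axisymmetric, and
$$\|\eta_0\|_{1+\alpha}\le\eps,\qquad h_*+\eta_0>0,$$
then problem \eqref{St} with $\Gamma_0=\Gamma_{\eta_0}$ has a classical solution
$\Gamma(t)=\Gamma_{\eta(t)}$ on a finite interval $(0,T)$, unique in the class of
Proposition~\ref{local}, and
\begin{equation}\label{law}
\hm(t)=\frac{\sigma}{2\mu}\,(T-t)\big(1+O((T-t)^\alpha)\big).
\end{equation}
The velocity is uniformly bounded, $\|\eta(t)\|_{1+\alpha}\le\Lambda$, and
$\eta(t)$ converges in $C^1$ as $t\to T$. The limit $h(T,\cdot)$ has a zero, and
the open region enclosed by $\Gamma_{\eta(T)}$ is disconnected.
\end{thm}

\begin{rems}
(a) One principal curvature at the waist equals $1/\hm$, so the solution has no
smooth continuation past $T$. If the waist is at $z(t)$, then
$$h\big(t,z(t)+y\hm\big)/\hm=1+O(\hm^\alpha|y|^{1+\alpha}).$$
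Thus the singularity is modelled on a shrinking round cylinder.

(b) No convexity or nondegeneracy of the neck is assumed. As $\Lambda$ is
arbitrary, the shape at time $T$ is as close to $X_*$ as we wish. In this sense
the break-up retains a memory of the initial shape.

(c) The same proof applies if the volume constraint is dropped and $P$ is a
given constant.

(d) The theorem does not cover inertia, a viscous gas, or perturbations without
axial symmetry. We also do not prove that $h(T,\cdot)$ has only one zero.
\end{rems}

Capillary break-up has been studied extensively by asymptotic analysis,
computation and experiment; see Eggers and Fontelos \cite{EF}. Similarity
solutions for liquid threads were found by Eggers \cite{Eg}, Papageorgiou
\cite{Pa}, and Lister and Stone \cite{LS}. For a bubble in a very viscous liquid,
the linear law in \eqref{law} and the persistence of memory were predicted and
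observed by Doshi et al.\ \cite{Do}; see also \cite{BWT,SDB}. Break-up has been
proved for one-dimensional slender-jet models, for instance by Renardy \cite{Re}.

For the full Stokes problem with surface tension, local solvability and the
stability of spheres are treated, in various configurations, in
\cite{GP,So,EP,PSb}. Spherical and cylindrical cavities at constant pressure
give explicit solutions that disappear all at once. For the Navier--Stokes
equations there are splash singularities \cite{CC,CS}, and we also mention the
recent work of Giga and Gu \cite{GG} on collapsing bubbles with surface tension.
As far as we know, the singularities obtained in this line of work are
self-contacts of a surface that stays smooth. The same is true of the exact
planar solutions in \cite{TV}. We are not aware of an earlier proof that a neck
pinches off in a three-dimensional viscous flow with surface tension.

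Our local theory uses an idea of Pr\"uss and Simonett \cite{PS}. The transport
term in the kinematic condition has the same order as the capillary relaxation,
so it is not a perturbation. It can, however, be frozen and moved into the linear
problem, whatever its size. This gives local solvability for
$C^{1+\alpha}$ surfaces. At the neck we freeze the axial
velocity along particle paths, and we show that what remains of the transport
term is negligible down to radius zero.

Two further ingredients are needed. First, we subtract the flow generated by a
line of sinks, as in slender-body theory \cite{Bu,Do}. An exact identity shows
that the remainder obeys a H\"older estimate independent of the neck radius.
Second, we bound the profile by Simon's method of scaling \cite{Si}, which
reduces the matter to a Liouville theorem for the linearization at the shrinking
cylinder.

Section 2 reformulates \eqref{St}. Section 3 contains the uniform linear estimate
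and the Liouville theorem. The a priori bound and Theorem~\ref{main} are proved in
Section 4. Auxiliary estimates and the local theory are placed in an appendix.

\section{The transformed problem}
By a change of the units of time and pressure we assume $\mu=1$ and $\sigma=2$.
We fix $\alpha\in(1/2,1)$ and put
$$\beta=\frac{\alpha}{1+\alpha},\qquad\text{so that}\qquad \beta<\alpha<2\beta .$$
A function $\eta$ is called \emph{admissible} if it is axisymmetric,
$\|\eta\|_{1+\alpha}\le\Lambda_0$ and $h>0$. Constants $C,c$ are uniform over all
admissible $\eta$. In particular they do not depend on $\hm$.

Define a tangent field $b$ and a function $v$ on $\Sigma$ by
$u\circ X_\eta=(dX_*+\eta\,dN)b+vN$. The kinematic condition becomes
\begin{equation}\label{kin}
\partial_t\eta+(b|\nabla\eta)=v .
\end{equation}
For axisymmetric solutions it reads, on the band,
\begin{equation}\label{kinh}
\partial_th+u_z\,\partial_zh=u_r .
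\end{equation}
Here $u_r$ and $u_z$ are the radial and axial components of $u$. If $\eta$ is
admissible, then $0<h(z+y)\le h(z)+h'(z)y+C|y|^{1+\alpha}$. A suitable choice of
$y$ gives Glaeser's inequality
\begin{equation}\label{Gl}
|h'(z)|\le Ch(z)^\beta,\qquad |z|\le3 .
\end{equation}

Let $\Omega$ be the exterior of $\Gamma=\Gamma_\eta$. For a vector field $A$ on
$\Gamma$ and $\phi\in C_c^\infty(\R^3,\R^3)$ we set
\begin{equation}\label{B}
\begin{split}
\cB(A,\phi)&=\int_\Gamma\big\{(\nu|(A|\nabla)\phi)-(A|\nu)\dv\phi\big\}\\
&=\int_\Omega\big\{\dv A\,\dv\phi-\textstyle\sum_{i,j}\partial_iA_j\,\partial_j\phi_i\big\}.
\end{split}
\end{equation}
By the divergence theorem, the second formula holds for any $H^1_{\rm loc}$
extension of $A$. Hence $\cB(A,\cdot)=0$ for constant $A$. Moreover
$\cB(\nu,\phi)=-\int_\Gamma\dv_\Gamma\phi$. The weak form of the Stokes system in
\eqref{St} is therefore
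\begin{equation}\label{weak}
\int_\Omega S(u,p):\nabla\phi=2\cB(\nu,\phi)+\int_\Gamma(P+\gamma_az)(\nu|\phi),
\qquad\dv u=0 .
\end{equation}

Let $\eta$ be admissible. Take $\chi\in C_c^\infty(-3,3)$ with $\chi=1$ on
$[-2,2]$, put $\varrho=\chi h$, and define
$$U=\nabla\,\frac12\int_\R\frac{\varrho(z+y)}{(r^2+y^2)^{1/2}}\,dy .$$
The sinks lie inside the bubble. So in $\Omega$ the field $U$ is solenoidal and
has symmetric gradient, and \eqref{B} gives
$\int_\Omega S(U,0):\nabla\phi=-2\cB(U,\phi)$. Consequently $w=u-U$ solves
\begin{equation}\label{rem}
\int_\Omega S(w,p):\nabla\phi=2\cB(\nu+U,\phi)+\int_\Gamma(P+\gamma_az)(\nu|\phi),
\qquad\dv w=0 .
\end{equation}
The gain is that $\nu$ and $U$ cancel to leading order on the neck. Indeed,
\begin{equation}\label{U}
U_r=-\varrho/r+R[\varrho],\qquad\partial_zU_z=Z[\varrho],\qquad
\partial_rU_z=\partial_zU_r,
\end{equation}
where
\begin{align*}
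R[\varrho](r,z)&=-\frac r2\int_\R
\frac{\varrho(z+y)-\varrho(z)-\varrho'(z)y}{(r^2+y^2)^{3/2}}\,dy,\\
Z[\varrho](r,z)&=\frac12\int_\R
\frac{y\,(\varrho'(z+y)-\varrho'(z))}{(r^2+y^2)^{3/2}}\,dy .
\end{align*}
These integrals converge whenever the H\"older seminorm $[\varrho']_\alpha$ is
finite, and they vanish for affine $\varrho$. For fixed $r$, the operators $R$ and
$Z$ are Fourier multipliers in $z$ with symbols
\begin{equation}\label{mult}
\big(1-r|k|K_1(r|k|)\big)/r\qquad\text{and}\qquad-k^2K_0(r|k|),
\end{equation}
where $K_0,K_1$ are the modified Bessel functions. For $|z|\le2$ we write
$U^\Gamma_r(z)=U_r(h(z),z)$ and $U_z^\Gamma(z)=U_z(h(z),z)$. Then
$U^\Gamma_r+1=R[\varrho](h(z),z)$.

We close this section with the function spaces. Let $\dot H^1(\Omega)$ consist of
all $\phi\in L_6(\Omega)$ with $\nabla\phi\in L_2(\Omega)$. Restrictions of
$C_c^\infty(\R^3)$ functions are dense in it. The Morrey space $\MM$ carries the
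norm
$$\|F\|_\MM^2=\int_\Omega|F|^2+\sup_{x\in\R^3,\ 0<s\le1}s^{-1-2\alpha}
\int_{\Omega\cap B_s(x)}|F|^2 .$$
Finally, $c^s(\Sigma)$ is the closure of $C^\infty(\Sigma)$ in $C^s(\Sigma)$.

\section{The Linearized Stokes Problem with a Thin Neck}
We first consider the problem
\begin{equation}\label{lin}
\int_\Omega S(w,p):\nabla\phi=\int_\Omega F:\nabla\phi+\int_\Omega(f|\phi)
\quad\text{for all }\phi\in\dot H^1(\Omega),\qquad\dv w=f_d .
\end{equation}

\begin{thm}\label{morrey}
Let $\eta$ be admissible, let $F,f_d\in\MM$, and let $f$ be bounded and supported
in a fixed ball. Then \eqref{lin} has exactly one solution
$(w,p)\in\dot H^1(\Omega)\times L_2(\Omega)$, and
$$\|\nabla w\|_\MM+\|p\|_\MM+\|w\|_{C^\alpha(\overline\Omega)}
\le C\big(\|F\|_\MM+\|f_d\|_\MM+\|f\|_\infty\big).$$
The same is true in the exterior of any closed, connected, embedded
$C^{1+\alpha}$ surface, with a constant depending on the surface.
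\end{thm}

\begin{proof}
(i) Given $g\in L_2(\Omega)$, extend it by zero. The restriction of
$\nabla\Delta^{-1}g$ to $\Omega$ has divergence $g$, and the $L_2$ norm of its
gradient is at most that of $g$. Together with Korn's inequality,
Lemma~\ref{geo}(b), this gives unique solvability for any right-hand side
$\ell\in\dot H^1(\Omega)'$, with
\begin{equation}\label{L2}
\|\nabla w\|_{L_2}+\|p\|_{L_2}\le C\big(\|\ell\|_{(\dot H^1)'}+\|f_d\|_{L_2}\big).
\end{equation}
The constant is unchanged when $\Omega$ is dilated.

(ii) Set
$$e(x,s)=\int_{\Omega\cap B_s(x)}(|\nabla w|^2+p^2),\qquad
g(x,s)=\int_{\Omega\cap B_s(x)}(|F|^2+f_d^2+s^2|f|^2).$$
For $x\in\Gamma$ let $l(x)=h(z)$ if $|z|\le3$, and $l(x)=1$ otherwise. Fix
$\lambda\in(1+2\alpha,3)$. We claim that there are $\vartheta\in(0,1)$ and $M>1$
such that
\begin{equation}\label{decay}
e(x,\vartheta s)\le\vartheta^\lambda e(x,s)+Mg(x,s)
\end{equation}
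whenever $s\le1/M$ and either $B_s(x)\subset\Omega$, or $x\in\Gamma$ and
$s/l(x)\notin[1/M,M]$.

The number $\vartheta$ is specified below. Suppose the claim fails for
$M=1,2,\dots$. After translation, dilation and normalization we obtain domains
$\Omega_n$ and solutions $(w_n,p_n)$ with
$$e_n(0,1)=1,\qquad g_n(0,1)\to0,\qquad e_n(0,\vartheta)>\vartheta^\lambda .$$
Along a subsequence, $\Omega_n\cap B_1$ converges to $\Omega_\infty\cap B_1$. For
interior balls $\Omega_\infty=\R^3$. If $s/l\to0$, then $\Omega_\infty$ is a
half-space. If $s/l\to\infty$, then \eqref{Gl} shows that the rescaled neck
shrinks to a line. A line is removable for $H^1$, so in this case we take
$\Omega_\infty=\R^3$.

By Lemma~\ref{geo}(c), after subtracting constants, $w_n$ is bounded in
$L_6(\Omega_n\cap B_{r_0})$. Extend $w_n$, $\nabla w_n$ and $p_n$ by zero. Along a
subsequence, $w_n\to W$ strongly in $L_2(B_{r_0})$, while
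$\nabla w_n\to\nabla W$ and $p_n\to\Pi$ weakly. Every
$\phi\in C_c^\infty(B_{r_0})$ is an allowed test function. Hence $(W,\Pi)$ solves
the homogeneous Stokes system in $\Omega_\infty\cap B_{r_0}$, with zero traction
on the flat boundary if there is one. By classical regularity theory \cite{GM},
$(W,\Pi)$ is smooth up to that boundary and
$$\int_{\Omega_\infty\cap B_\vartheta}(|\nabla W|^2+\Pi^2)\le C_0\vartheta^3,
\qquad\vartheta\le r_0/4,$$
with $C_0$ depending only on $r_0$. We choose $\vartheta\le r_0/4$ so that
$C_0\vartheta^3<\vartheta^\lambda$. A contradiction follows once we know that the
convergence is strong on $B_{r_0/4}$.

Extend $(W,\Pi)$ smoothly to $B_{r_0/2}$, and let
$\psi\in C_c^\infty(B_{r_0/2})$ equal $1$ on $B_{r_0/4}$. We apply \eqref{L2} in
$\Omega_n$ to $(\tilde w_n,\tilde p_n)=\psi\,(w_n-W,p_n-\Pi)$. Clearly
$\dv\tilde w_n\to0$ in $L_2(\Omega_n)$. Let $\phi_n$ be bounded in
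$\dot H^1(\Omega_n)$. By Lemma~\ref{geo}(a) we may assume that $\phi_n$ converges
to some $\phi$ weakly in $\dot H^1(\R^3)$ and strongly in $L_{2,\rm loc}$. With
$S_n=S(w_n-W,p_n-\Pi)$ we have
$$\int_{\Omega_n}S(\tilde w_n,\tilde p_n):\nabla\phi_n
=\int_{\Omega_n}S_n:\nabla(\psi\phi_n)-\int_{\Omega_n}(S_n\nabla\psi|\phi_n)+o(1).$$
The last integral tends to zero, as $S_n$ tends to zero weakly. In the first
integral on the right, the part with $(w_n,p_n)$ tends to zero because
$g_n(0,1)\to0$. The part with $(W,\Pi)$ tends to
$-\int_{\Omega_\infty}S(W,\Pi):\nabla(\psi\phi)=0$. So \eqref{L2} gives
$\nabla\tilde w_n,\tilde p_n\to0$ in $L_2(\Omega_n)$, and \eqref{decay} is proved.

(iii) Let the data have norm one, so that $g(x,s)\le Cs^{1+2\alpha}$. For
$x\in\Gamma$ we iterate \eqref{decay} from $s=1/M$ downward, starting from
\eqref{L2}. The excluded radii form an interval with fixed ratio $M^2$, and
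crossing it costs only a fixed factor. Since $\lambda>1+2\alpha$, we obtain
$e(x,s)\le Cs^{1+2\alpha}$.

For $x\in\Omega$ and $s\ge\operatorname{dist}(x,\Gamma)$, this bound applies to a
ball of radius $2s$ centred on $\Gamma$. For smaller $s$ we continue with the
interior case of \eqref{decay}. The H\"older bound follows from
Lemma~\ref{geo}(d). For a fixed surface the proof is the same, with $l=1$.
\end{proof}

We turn to the linearized evolution. Let $\delta\in C^1(\R^m)$ satisfy
$\delta(0)=0$, $\nabla\delta(0)=0$ and $[\nabla\delta]_\alpha<\infty$. We consider
two model geometries.
\begin{itemize}
\item[(F)] $m=2$, $\Omega$ is a half-space with boundary $\R^2$, and
$A=-\nabla\delta$.
\item[(Z)] $m=1$, $\Omega=\{r>a\}$, and $A=A_re_r+A_ze_3$ with
$$A_r=R[\delta](a,\cdot),\qquad A_z'=Z[\delta](a,\cdot)-\delta''.$$
\end{itemize}
By a \emph{model solution} we mean a pair $(W,\Pi)$, axisymmetric in case (Z),
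such that $[W]_\alpha<\infty$, the norms of $\nabla W$ and $\Pi$ in
$L_2(\Omega\cap B_s)$ grow at most polynomially in $s$, and
\begin{equation}\label{model}
\int_\Omega S(W,\Pi):\nabla\phi=2\cB(A,\phi)\quad\text{for }\phi\in C_c^\infty(\R^3),
\qquad\dv W=0 .
\end{equation}
The boundary symbols are $\mathsf s(k)=-|k|$ in case (F) and
$\mathsf s(k)=a^{-1}\omega(a|k|)$ in case (Z), where
$$\omega(\xi)=\frac{Q-\xi^2}{1+\xi^2-Q^2},\qquad Q=\frac{\xi K_0(\xi)}{K_1(\xi)} .$$
Since $0<K_0<K_1$, the denominator exceeds $1$.

\begin{thm}\label{liou}
{\rm(a)} For a model solution, $G=(W+A|\nu)|_{\partial\Omega}$ satisfies
$\hat G=\mathsf s\hat\delta$ on $\R^m\setminus\{0\}$. In particular, $\delta$
determines $G$ up to a constant.

{\rm(b)} Let $-\infty\le\tau_0<0$, and in case {\rm(Z)} let $a=a_0-\tau$ with
$a_0\ge0$. Suppose that $\delta(\tau,\cdot)$, $\tau_0<\tau<0$, is a continuous
family as above with $[\nabla\delta(\tau)]_\alpha\le C$. Suppose that $G$ is
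measurable, $|G(\tau,y)|\le C|y|^\alpha$, and
$\hat G(\tau)=\mathsf s\hat\delta(\tau)$ for $k\ne0$. Suppose finally that
$$\delta(\tau_2)-\delta(\tau_1)-\int_{\tau_1}^{\tau_2}G(\tau)\,d\tau$$
is affine in $y$ for all $\tau_1<\tau_2$. If $\tau_0=-\infty$, or if
$\delta(\tau)\to0$ locally uniformly as $\tau\to\tau_0$, then $\delta=0$.
\end{thm}

\begin{proof}
(i) Let $(\phi,\pi)$ be a decaying solution of the Stokes system in $\Omega$,
axisymmetric in case (Z), whose traction has tangential Fourier transform in
$C_c^\infty(\R^m\setminus\{0\})$. It decays rapidly in all directions, so it may
be used in \eqref{model}. Integration by parts gives
$$-\int_{\partial\Omega}(S(\phi,\pi)\nu|W)=2\cB(A,\phi).$$
This identity determines the Fourier transform of $W|_{\partial\Omega}$ for
$k\neq0$, and it also holds when $W$ is a decaying solution. We may therefore
compute with decaying Fourier modes.

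In case (F) the traction is normal, with transform $2|k|^2\hat\delta$. The normal
velocity of the decaying mode is $-1/(2|k|)$ times the traction. Thus
$\hat G=-|k|\hat\delta$.

In case (Z), \eqref{B} gives the traction
$$S_{rr}=2(A_r/a+A_z'),\qquad S_{rz}=-2A_r'.$$
With $\xi=a|k|$, the decaying modes are
$$\hat W_r=\frac{c_1K_1(|k|r)+c_2|k|rK_0(|k|r)}{K_1(\xi)},\qquad
\hat\Pi=\frac{2c_2|k|K_0(|k|r)}{K_1(\xi)},$$
where $\hat W_z$ is determined by $\dv W=0$. At $r=a$ they satisfy
$\hat W_r=c_1+c_2Q$ and
$$\hat S_{rr}=-\frac2a\big[c_1(Q+1)+c_2\xi^2\big],\qquad
\hat S_{rz}=2ik\big[c_1+c_2(Q-1)\big].$$
The condition for $S_{rz}$ reads $c_1+c_2(Q-1)=-\hat A_r$, and so $\hat G=c_2$.
Eliminating $c_1$ and using \eqref{mult}, we find
$$(1+\xi^2-Q^2)c_2=Q\hat A_r-a\widehat{A_z'}
=\big[Q(1-\xi K_1)-\xi^2(1-K_0)\big]\frac{\hat\delta}a=(Q-\xi^2)\frac{\hat\delta}a .$$
This proves the formula in (a). Two functions $G$ for the same $\delta$ differ by
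a polynomial with finite $\alpha$-H\"older seminorm, that is, by a constant.

(ii) Fix $\tau_2\in(\tau_0,0)$ and $\psi$ with
$\hat\psi\in C_c^\infty(\R^m\setminus\{0\})$. Define $\psi_\tau$ by
$$\hat\psi_\tau(k)=\exp\Big(\int_\tau^{\tau_2}\mathsf s(\tau',k)\,d\tau'\Big)\hat\psi(k).$$
As $\psi_\tau$ annihilates affine functions, $\int\delta(\tau)\psi_\tau\,dy$ does
not depend on $\tau$. If $\tau_0$ is finite, it tends to zero as $\tau\to\tau_0$.

Let $\tau_0=-\infty$. The expansions of $K_0,K_1$ at infinity give
$Q=\xi-1/2+O(1/\xi)$. Hence $\omega(\xi)=-\xi+O(1)$, and all derivatives of
$\omega$ grow at most polynomially. In both geometries, therefore,
$\psi_\tau\to0$ in the Schwartz topology as $\tau\to-\infty$. Since
$|\delta(\tau,y)|\le C|y|^{1+\alpha}$, the integral again tends to zero.

It follows that $\hat\delta(\tau_2)$ is supported at the origin. So
$\delta(\tau_2)$ is a polynomial bounded by $C|y|^{1+\alpha}$, and it vanishes.
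\end{proof}

\begin{rems}
(a) The symbol $\omega(\xi)$ is positive for small $\xi$, so long waves are
amplified. The Liouville theorem holds because every fixed wavelength was short,
compared with the radius, in the distant past.

(b) Before the transport is frozen, the resolvent symbols are
$\lambda+i(b|k)-\mathsf s(k)$. They are the counterparts of the boundary symbol in
\cite[Section 3]{PS}.
\end{rems}

\section{The nonlinear problem}
Let $\cU_\alpha$ be the set of all $\eta\in c^{1+\alpha}(\Sigma)$, not necessarily
axisymmetric, with $\|\eta\|_{C^1}<2\Lambda_0$ and $h>0$.

\begin{prop}\label{local}
For $\eta_0\in\cU_\alpha$, problem \eqref{St} has a unique maximal solution
$$\eta\in C([0,T);\cU_\alpha)\cap C^1([0,T);c^\alpha(\Sigma)).$$
It is smooth for $t>0$, and it is axisymmetric if $\eta_0$ is. If $T<\infty$ and
$\|\eta(t)\|_{1+\alpha}\le\Lambda_0$ on $[0,T)$, then the infimum of $h$ over
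$[0,T)$ and the band is zero.
\end{prop}

We prove this at the end of the appendix. The next result describes the velocity
at a fixed time.

\begin{prop}\label{vel}
Let $\eta$ be admissible, let $(u,p,P)$ solve \eqref{weak} with
$\int_\Gamma(u|\nu)=0$, and put $w=u-U$. Then
$$|P|+\|u\|_\infty+\|w\|_{C^\alpha(\overline\Omega)}+\|\nabla w\|_\MM+\|p\|_\MM\le C .$$
On $\Gamma\cap\{|z|\le2\}$ we have $|w_r|+|u_r+1|\le Ch^\alpha$.
\end{prop}

\begin{proof}
(i) We bring the right-hand side of \eqref{rem} into the form \eqref{lin}. Take
$\chi_1\in C_c^\infty(-2,2)$ with $\chi_1=1$ on $[-3/2,3/2]$, and set
$$\kappa(z)=\chi_1(z)U_z^\Gamma(z),\qquad A^0=\nu+U-\kappa e_3 .$$
We claim that $\|A^0\|_{C^\alpha(\Gamma)}\le C$. For $|z|\ge1$ this is clear,
since there the surface stays away from the sinks. For $|z|\le3/2$,
$$A^0=a^0(z)e_r-\frac{h'}{\sqrt{1+h'^2}}\,e_3,\qquad
a^0=U_r^\Gamma+\frac1{\sqrt{1+h'^2}} .$$
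By Lemma~\ref{sink}, \eqref{Gl} and $2\beta>\alpha$, we have
$[a^0]_\alpha\le C$ and $|a^0|\le Ch^\alpha$. Between points $x,x'$ of the neck,
$e_r$ changes by at most $C\min\{1,|x-x'|/h\}$. The claim follows.

Let $d=\operatorname{dist}(\cdot,\Gamma)$. The Whitney extension of $A^0$
\cite[Chapter VI]{St}, cut off outside a fixed ball, has gradient bounded by
$Cd^{\alpha-1}$. By \eqref{B} and Lemma~\ref{geo}(e),
$\cB(A^0,\phi)=\int_\Omega F^0:\nabla\phi$ with $\|F^0\|_\MM\le C$.

For the axial part, we use \eqref{B} and integrate by parts in the planes
$z={\rm const}$. This gives
$$\cB(\kappa e_3,\phi)=\int_\Omega\kappa'(\partial_1\phi_1+\partial_2\phi_2)
=\int_\Omega F^1:\nabla\phi,\qquad
F^1=\kappa'\,\frac{h^2}{r^2}\,(e_r\otimes e_r-e_\theta\otimes e_\theta).$$
Indeed, in each plane both tensors are divergence-free and have the same traction
on the circle $r=h$. By Lemma~\ref{sink},
$|F^1|\le Ch^{1+\alpha}r^{-2}\le Cr^{\alpha-1}$, and $F^1$ is supported in
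$|z|\le2$. Hence $\|F^1\|_\MM\le C$.

Finally, for $q\in C_c^\infty(\R^3)$ we have
$\int_\Gamma q(\nu|\phi)=-\int_\Omega\{q\dv\phi+(\nabla q|\phi)\}$, which has the
form required in \eqref{lin}.

(ii) Write $w=w^0+Pw^1$, where $w^0$ solves \eqref{rem} with $P=0$ and $w^1$
corresponds to the right-hand side $\int_\Gamma(\nu|\phi)$. By (i) and
Theorem~\ref{morrey}, both satisfy the asserted H\"older and Morrey bounds.

Test the equation for $w^1$ with $(x-x_0)/|x-x_0|^3$, where $x_0$ is a fixed point
well inside one end of the dumbbell. This gives $\|Dw^1\|_{L_2}\ge c$. Testing with
$w^1$ then yields $\int_\Gamma(w^1|\nu)=2\|Dw^1\|_{L_2}^2\ge c$. As $U+w^0$ is
bounded, the volume constraint implies $|P|\le C$.

The values of $w$ at opposite points of the circle $r=h(z)$ differ by
$2w_re_r$. Hence $|w_r|\le Ch^\alpha$, and Lemma~\ref{sink} gives the bound for
$u_r+1$.
\end{proof}

As long as a solution is admissible, \eqref{kinh} and Proposition~\ref{vel} give
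\begin{equation}\label{ode}
\|\partial_t\eta\|_\infty\le C,\qquad
\Big|\frac d{dt}\hm+1\Big|\le C\hm^\alpha\quad\text{for a.e. }t,
\end{equation}
the second bound provided $\hm$ is small. Note that
$\hm(0)\le\|\eta_0\|_\infty$. So if $\eta_0$ is small, $\hm$ decreases at a rate of
at least $1/2$, and the solution can stay admissible for a time of at most
$2\|\eta_0\|_\infty$. We now show that it stays admissible as long as it exists.

\begin{thm}\label{apriori}
For every $\Lambda\in(0,\Lambda_0]$ there is $\eps>0$ such that, for $\eta_0$ as
in Theorem~\ref{main}, the maximal solution satisfies
$\|\eta(t)\|_{1+\alpha}<\Lambda$ on $[0,T)$.
\end{thm}

\begin{proof}
(i) Suppose not. Then there are solutions $\eta_n$ with
$\|\eta_n(0)\|_{1+\alpha}\to0$, and first times $t_n$ at which
$\|\eta_n(t_n)\|_{1+\alpha}=\Lambda$. By \eqref{ode}, $t_n\to0$ and $\eta_n\to0$
uniformly on $[0,t_n]\times\Sigma$. By interpolation, also $\nabla\eta_n\to0$
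uniformly. Hence there are points $s_n,s_n'\in\Sigma$ at a distance $\rho_n\to0$
such that, in local coordinates,
\begin{equation}\label{osc}
|\nabla\eta_n(t_n,s_n)-\nabla\eta_n(t_n,s_n')|\ge c\Lambda\rho_n^\alpha .
\end{equation}
Passing to a subsequence, we have $s_n\to s_\infty$ and
$-t_n/\rho_n\to\tau_0\in[-\infty,0]$, and one of three cases occurs.
\begin{itemize}
\item[(I)] $s_\infty$ is not a zero of $h_*$.
\item[(II)] $s_\infty$ is a zero of $h_*$, and $h_n(t_n,s_n)/\rho_n\to\infty$.
\item[(III)] $s_\infty$ is a zero of $h_*$, and $h_n(t_n,s_n)/\rho_n\to a_0\in[0,\infty)$.
\end{itemize}
In case (I) we choose coordinates in which $dX_*$ is an isometry at $s_\infty$.
We let $\nu_\infty$ be the normal at that point and put
$f_n=(N(s_\infty)|\nu_\infty)\eta_n$. In cases (II) and (III) we use the single
coordinate $z$, take $s_n,s_n'$ on one meridian, and put $f_n=\chi h_n$. From now
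on we often omit the index $n$.

(ii) We freeze the transport. Let $\zeta(t)$ solve $\dot\zeta=b(t,\zeta)$ with
$\zeta(t_n)=s_n$; on the band, $b=u_z$. Since $b$ is bounded there and near
$s_\infty$, we have $\zeta\to s_\infty$ uniformly on $[0,t_n]$. For
$t=t_n+\rho\tau\in[0,t_n]$ define
\begin{align*}
H_n(\tau,y)&=\rho^{-1-\alpha}\big[f(t,\zeta(t)+\rho y)-f(t,\zeta(t))\big],\\
\delta_n(\tau,y)&=H_n(\tau,y)-(\nabla_yH_n(\tau,0)|y).
\end{align*}
Then $[\nabla\delta_n(\tau)]_\alpha\le C$. In what follows, $o(1)$ and $O(1)$ are
uniform for bounded $(\tau,y)$. We write $[g]_0^y$ for the difference of the values
of $g$ at the surface points with coordinates $\zeta+\rho y$ and $\zeta$. We claim
that
\begin{equation}\label{Ht}
\partial_\tau H_n=G_n+o(1),\qquad
G_n=\rho^{-\alpha}\cdot
\begin{cases}
[(w|\nu_\infty)]_0^y&\text{in case (I)},\\
[w_r]_0^y&\text{in case (II)},\\
[w_r+U_r^\Gamma]_0^y&\text{in case (III)}.
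\end{cases}
\end{equation}

In case (I), \eqref{kin} gives
$$\partial_\tau H_n=(N(s_\infty)|\nu_\infty)\,\rho^{-\alpha}
\big\{[v]_0^y-([b]_0^y|\nabla\eta)\big\}.$$
Near $X_*(s_\infty)$ the field $U$ is uniformly Lipschitz. So
$[b]_0^y=O(\rho^\alpha)$, and the last term is $o(1)$ because $\nabla\eta\to0$.
Moreover, $v$ is a linear function of $u$ whose coefficients are smooth in
$(s,\eta)$. At $(s_\infty,0)$ this function is
$(u|\nu_\infty)/(N(s_\infty)|\nu_\infty)$. This proves \eqref{Ht} in case (I).

In cases (II) and (III), \eqref{kinh} gives
\begin{equation}\label{Ht2}
\partial_\tau H_n=\rho^{-\alpha}[u_r]_0^y
-\rho^{-\alpha}[u_z]_0^y\;\partial_zh(t,\zeta+\rho y).
\end{equation}
In these cases $h\to0$ and $\partial_zh\to0$ at the points considered. Also
$\frac d{dt}h(t,\zeta(t))=u_r=-1+o(1)$ by Proposition~\ref{vel}. Therefore
\begin{equation}\label{radius}
\rho^{-1}h(t,\zeta+\rho y)=\rho^{-1}h(t_n,s_n)-\tau+o(1).
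\end{equation}
In case (II), Lemma~\ref{sink} shows that $[U_r^\Gamma]_0^y$ and
$[U_z^\Gamma]_0^y$ are $O(\rho h^{\alpha-1})=o(\rho^\alpha)$. Thus
$[u_z]_0^y=O(\rho^\alpha)$, and \eqref{Ht} follows. In case (III) we have
$h=O(\rho)$, so $\partial_zh=O(\rho^\beta)$ by \eqref{Gl}. Lemma~\ref{sink} gives
$[u_z]_0^y=O(\rho^\beta)$. The last term of \eqref{Ht2} is then
$O(\rho^{2\beta-\alpha})=o(1)$, however small $h/\rho$ may be. This proves
\eqref{Ht}.

In all cases $|G_n|\le C|y|^\alpha$. So $H_n$ is locally uniformly Lipschitz in
$\tau$. By interpolation, $\nabla H_n(\tau)-\nabla H_n(\tau')$ is locally small for
$\tau'$ near $\tau$, uniformly in $n$. Hence a subsequence of
$(\delta_n,\nabla\delta_n)$ converges locally uniformly to some
$(\delta,\nabla\delta)$, up to and including $\tau=0$. Since $h_*$ is smooth,
\eqref{osc} gives
\begin{equation}\label{nz}
\delta(0,\cdot)\ne0 .
\end{equation}
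If $\tau_0$ is finite, then $\delta(\tau_0,\cdot)=0$, because
$\|\eta_n(0)\|_{1+\alpha}\to0$. In particular $\tau_0<0$.

(iii) Fix $\tau\in(\tau_0,0)$. In cases (I) and (II) let $x_n$ be a surface point
with coordinate $\zeta(t)$. In case (III) let $x_n=\zeta(t)e_3$. The domains
$\Omega_n=(\Omega(t)-x_n)/\rho$ converge locally in $C^1$. The limit is a
half-space in cases (I) and (II). In case (III) it is $\{r>a\}$ with
$a=a_0-\tau>0$, by \eqref{radius}. Set
\begin{gather*}
W_n(x)=\rho^{-\alpha}\big(w(x_n+\rho x)-c_n\big),\qquad
\Pi_n(x)=\rho^{1-\alpha}p(x_n+\rho x),\\
A_n(x)=\rho^{-\alpha}\big((\nu+U)(x_n+\rho x)-c_n'\big).
\end{gather*}
The constants $c_n,c_n'$ are the values of $w$ and $\nu+U$ at the surface point
with coordinate $\zeta(t)$. In case (III) we keep only their axial parts. By
\eqref{rem} and $|P|\le C$, for each $\phi\in C_c^\infty(\R^3)$,
\begin{equation}\label{resc}
\int_{\Omega_n}S(W_n,\Pi_n):\nabla\phi=2\cB(A_n,\phi)+O(\rho^{1-\alpha}),
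\end{equation}
where $\cB$ is now taken on $\partial\Omega_n$.

We show that $A_n$ converges locally uniformly to the field $A$ of Section 3 that
belongs to $\delta(\tau)$.

In case (I), $U$ contributes $O(\rho^{1-\alpha})$. The normal is a smooth function
of $(s,\eta,\nabla\eta)$, and linearizing it gives $A_n\to-\nabla\delta$.

In case (II), the increments of $U^\Gamma_r$, $U^\Gamma_z$ and
$(1+h'^2)^{-1/2}$ are $o(\rho^\alpha)$. The vector $e_r$ changes by $O(\rho/h)$,
while the radial components of $\nu+U$ and $w$ are $O(h^\alpha)$. So the change of
$e_r$ also contributes $o(\rho^\alpha)$. Hence $A_n\to-\delta'e_3$. This is geometry
(F), with $\delta$ and $G_n$ independent of the azimuthal variable.

In case (III) we have $h'^2=O(\rho^{2\beta})=o(\rho^\alpha)$. By homogeneity, the
radial component of $A_n$ equals $R[\delta_n](h/\rho,y)+o(1)$. By
Lemma~\ref{sink}, the axial component equals
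$$\int_0^yZ[\delta_n](h/\rho,y')\,dy'-\delta_n'(y)+o(1).$$
As $[\delta_n']_\alpha\le C$ on all of $\R$, dominated convergence gives the field
$A$ of geometry (Z).

By Proposition~\ref{vel}, $[W_n]_\alpha\le C$, and the integral of
$|\nabla W_n|^2+\Pi_n^2$ over $\Omega_n\cap B_s$ is at most $Cs^{1+2\alpha}$. So
every subsequence has a further subsequence along which $W_n$ converges locally
uniformly and $(\nabla W_n,\Pi_n)$ converges weakly in $L_{2,\rm loc}$. By
\eqref{resc}, the limit is a model solution. Along that subsequence, $G_n(\tau,y)$
converges to
$$G(\tau,y)=(W+A|\nu)(y)-(W+A|\nu)(0).$$
By Theorem~\ref{liou}(a), this limit depends only on $\delta(\tau)$. Hence the
whole sequence $G_n(\tau,\cdot)$ converges to $G(\tau,\cdot)$, for every
$\tau\in(\tau_0,0)$, and $\hat G=\mathsf s\hat\delta$ for $k\neq0$.

(iv) Integrate \eqref{Ht} over $(\tau_1,\tau_2)$ and pass to the limit by
dominated convergence. Since $H_n-\delta_n$ is linear in $y$, the function
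$\delta(\tau_2)-\delta(\tau_1)-\int_{\tau_1}^{\tau_2}G\,d\tau$ is affine.
Theorem~\ref{liou}(b) gives $\delta(\tau)=0$ for $\tau<0$. By continuity
$\delta(0)=0$, which contradicts \eqref{nz}.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}:}
Choose $\eps$ as in Theorem~\ref{apriori}, and so small that \eqref{ode} makes
$\hm$ decrease at a rate of at least $1/2$. The maximal solution is admissible on
$[0,T)$, so $T\le2\eps$. By Proposition~\ref{local}, $\hm(t)\to0$ as $t\to T$.
Integrating \eqref{ode} from $t$ to $T$ gives first $\hm\le C(T-t)$, and then
$$\hm(t)=(T-t)+O\big((T-t)^{1+\alpha}\big).$$
In the original units this is \eqref{law}.

The velocity is bounded by Proposition~\ref{vel}. By \eqref{ode} and
interpolation, $\eta(t)$ converges in $C^1$, and $h(T,z_*)=0$ for some
$z_*\in(-1,1)$. The plane $z=z_*$ does not meet the open region enclosed by
$\Gamma_{\eta(T)}$, and it separates the two ends of the dumbbell.\hfill$\square$

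\section{Appendix}
We collect here the geometric inequalities and the bounds for $U$, and we prove
Proposition~\ref{local}.

\begin{lem}\label{geo}
Let $\eta$ be admissible, $\phi\in\dot H^1(\Omega)$, $x\in\overline\Omega$ and
$s>0$. With uniform constants $C$ and $r_0\in(0,1)$, the following hold.
\begin{itemize}
\item[(a)] $\phi$ has an extension $\tilde\phi\in\dot H^1(\R^3)$ with
$\|\nabla\tilde\phi\|_{L_2}\le C\|\nabla\phi\|_{L_2(\Omega)}$.
\item[(b)] If $\phi$ is a vector field, then
$\|\nabla\phi\|_{L_2(\Omega)}\le C\|D\phi\|_{L_2(\Omega)}$.
\item[(c)] $|\Omega\cap B_s(x)|\ge s^3/C$, and
$\inf_c\|\phi-c\|_{L_6(\Omega\cap B_{r_0s}(x))}\le C\|\nabla\phi\|_{L_2(\Omega\cap B_s(x))}$.
\item[(d)] $\|\phi\|_{C^\alpha(\overline\Omega)}\le C\|\nabla\phi\|_\MM$.
\item[(e)] With $d=\operatorname{dist}(\cdot,\Gamma)$, we have
$\int_{\Omega\cap B_s(x)}d^{2\alpha-2}\le Cs^{1+2\alpha}$.
\end{itemize}
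\end{lem}

\begin{proof}
We first show that $\Omega$ is a uniform domain, with constants independent of
$\eta$. This means that any $x,x'\in\Omega$ can be joined by a curve of length at
most $C|x-x'|$ along which $d$ is at least $1/C$ times the distance to the nearer
endpoint.

For nearby points in the slab $|z|\le2$, use the coordinate $y=r-h(z)$, which is
comparable to $d$. From each endpoint, increase $y$ to the value
$\max\{y(x),y(x')\}+|x-x'|$. Then vary $z$ and $\theta$ with $y$ fixed. This curve
has the required properties for every value of $\hm$. Nearby points elsewhere are
handled by uniform Lipschitz charts. Distant points are first moved a fixed
distance away from $\Gamma$ and then joined in the exterior of $X_*(\Sigma)$,
which is connected.

Assertion (a) is Jones's extension theorem for uniform domains \cite{Jo}.

For a large fixed $s_1$, the set $\Omega\cap B_{2s_1}(0)$ is a John domain with a
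uniform constant. Korn's inequality modulo rigid motions holds there, with a
constant depending only on the John constant and the diameter \cite{ADM}. The
classical Korn inequality in $\R^3\setminus B_{s_1}(0)$ controls the rigid motion.
This gives (b).

The connecting curves also show that $\Omega\cap B_{r_0s}(x)$ lies in a John
domain contained in $\Omega\cap B_s(x)$, which contains a ball of radius $s/C$.
The Sobolev--Poincar\'e inequality for John domains \cite{Bo} gives (c).
Campanato's characterization of H\"older functions then gives (d).

Finally, for $s'\le s$ the set $\{d<s'\}\cap\Omega\cap B_s(x)$ has measure at most
$Cs's^2$. In the neck this is seen from the coordinate $y$. As $2\alpha-2>-1$,
assertion (e) follows.
\end{proof}

\begin{lem}\label{sink}
Let $\eta$ be admissible. Then $\|U\|_{L_\infty(\Omega)}\le C$, and for $|z|\le2$,
\begin{gather*}
|U_r^\Gamma+1|\le Ch^\alpha,\qquad
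|(U_r^\Gamma)'|+|(U_z^\Gamma)'|\le Ch^{\alpha-1},\\
\big|(U_z^\Gamma)'-Z[\varrho](h(z),z)\big|\le Ch^{2\beta-1},\qquad
[U_r^\Gamma]_\alpha+[U_z^\Gamma]_\beta\le C .
\end{gather*}
\end{lem}

\begin{proof}
Since $[\varrho']_\alpha\le C$ and $\alpha<1$, the defining integrals give
$$|R[\varrho]|\le Cr^\alpha,\qquad|\nabla R[\varrho]|+|Z[\varrho]|\le Cr^{\alpha-1}.$$
As $U^\Gamma_r+1=R[\varrho](h(z),z)$, the bounds for $U_r^\Gamma$ and its
derivative follow.

By \eqref{U} and \eqref{Gl}, for $|z|\le2$ and $h(z)\le r\le C$ we have
\begin{equation}\label{drU}
|\partial_rU_z|=|-h'/r+\partial_zR[\varrho]|\le Cr^{\beta-1},\qquad
|\partial_zU_z|\le Cr^{\alpha-1}.
\end{equation}
Now $(U_z^\Gamma)'=Z[\varrho]+h'\partial_rU_z$ and $2\beta>\alpha$. This gives the
two bounds for $(U_z^\Gamma)'$.

For the H\"older bound on $U_r^\Gamma$ at points $z,z'$, we use the derivative
bound if $|z-z'|\le ch(z)$. Otherwise $h(z)+h(z')\le C|z-z'|$, and we use the
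pointwise bound. For $U_z^\Gamma$, we integrate \eqref{drU} along a path that goes
outward by a multiple of $|z-z'|$, then parallel to the axis, and then back to the
surface.

The same integration in $r$ shows that $U_z$ is bounded near the neck, and there
$|U_r|\le h/r+Cr^\alpha\le C$. The rest of $\Omega$ has a fixed distance from the
sinks.
\end{proof}

\noindent{\bf Proof of Proposition \ref{local}:}
(i) For a $C^{1+\alpha}$ embedding $X:\Sigma\to\R^3$ put $\mathcal V(X)=u\circ X$.
Here $u$ solves \eqref{weak} outside $X(\Sigma)$, with $P$ fixed by the volume
constraint. We show that $\mathcal V$ is a smooth map from $C^{1+\alpha}$ to
$C^\alpha$.

For $X$ near $X_0$, extend $X\circ X_0^{-1}-\mathrm{id}$ by a fixed linear
extension operator. This gives a $C^{1+\alpha}$ diffeomorphism $\Phi$ of $\R^3$
that depends affinely on $X$. Pull \eqref{weak} back by $\Phi$, and represent
$\cB(\nu,\cdot)$ through the Whitney extension of $\nu\circ\Phi$. The result is
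\eqref{lin} on a fixed domain, with two changes. Its coefficients are small
perturbations that depend smoothly on $X$ in $L_\infty$. Its data depend smoothly
on $X$ in $\MM$ and $L_\infty$. Bounded functions are multipliers on $\MM$, so
Theorem~\ref{morrey} and a Neumann series give the claim for fixed $P$. As in step
(ii) of the proof of Proposition~\ref{vel}, $P$ is a quotient of two fluxes with
nonzero denominator, so it is smooth in $X$ as well.

The map $\mathcal V$ sends smooth embeddings to smooth fields, and it commutes
with reparametrization. Hence \eqref{St} takes the form
$$\partial_t\eta=\cF(\eta):=\frac{(\mathcal V(X_\eta)|\nu)}{(N|\nu)},\qquad
\cF\in C^\infty(\cU_\alpha,c^\alpha(\Sigma)).$$

(ii) Let $\eta\in\cU_\alpha$ be smooth. A variation $\psi$ of $\eta$ displaces the
surface normally by $(N|\nu)\psi$. The Eulerian variation of $(u,p)$ solves the
Stokes system with traction $-2\Delta_\Gamma((N|\nu)\psi)\,\nu$, up to a
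differential operator of first order and a term of rank one. The
traction-to-velocity map of a smooth domain is a classical pseudodifferential
operator of order $-1$. Its normal-normal principal symbol is $-1/(2|k|)$, as in
geometry (F). Compare \cite{GP,EP}.

With \eqref{kin} we find that $\cF'(\eta)$ is a classical operator of order one.
Its principal symbol is $-|k|-i(b|k)$, where $|k|$ is measured in the metric of
$\Gamma_\eta$. For $\operatorname{Re}\lambda\ge0$,
$$|\lambda|+|k|\le(2+|b|)\,\big|\lambda+|k|+i(b|k)\big| .$$
So the operator is parameter-elliptic for every size of $b$, as in
\cite[Section 3]{PS}.

We freeze coefficients on a fine partition of unity and use Mikhlin's theorem in
H\"older spaces. This shows that $\lambda-\cF'(\eta)$ is invertible for
$\operatorname{Re}\lambda\ge\lambda_0(\eta)$, and that
$\psi=(\lambda-\cF'(\eta))^{-1}f$ satisfies
\begin{equation}\label{res}
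|\lambda|\,\|\psi\|_\alpha+\|\psi\|_{1+\alpha}\le M\|f\|_\alpha+C_\eta\|f\|_\infty .
\end{equation}
The constant $M$ comes from the frozen multipliers. It depends only on sup-norm
bounds for $b$, the metric and its inverse. The smoothness of $\eta$ enters through
the cut-offs and commutators, and so only through $\lambda_0$ and $C_\eta$.

The last term in \eqref{res} can be removed. By mollification, write $f=f_1+f_2$
with
$$\|f_1\|_\alpha+\|f_2\|_\alpha\le C\|f\|_\alpha,\qquad
C_\eta\|f_2\|_\infty\le\|f\|_\alpha,\qquad\|f_1\|_{1+\alpha}\le C'_\eta\|f\|_\alpha .$$
Apply \eqref{res} to $f_2$. For $f_1$ use the identity
$$(\lambda-\cF')^{-1}f_1=\lambda^{-1}f_1+\lambda^{-1}(\lambda-\cF')^{-1}\cF'f_1 .$$
After enlarging $\lambda_0(\eta)$, we obtain \eqref{res} without its last term and
with $M$ replaced by $C(M+1)$.

(iii) For general $\eta\in\cU_\alpha$, take smooth $\eta_n\to\eta$ in
$c^{1+\alpha}$. The fields $b$ and the metrics converge uniformly, so the constant
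just obtained is the same for all $n$. Also $\cF'(\eta_n)\to\cF'(\eta)$ in operator
norm. By a Neumann series, $\cF'(\eta)$ generates an analytic semigroup in
$c^\alpha$ with domain $c^{1+\alpha}$. The same holds with $\alpha$ replaced by any
$\alpha'\in(1/2,\alpha)$.

The spaces $c^s$ are continuous interpolation spaces. By the theorem of Da Prato
and Grisvard \cite{DG}, $\cF'(\eta)$ therefore has continuous maximal regularity
for the pair $(c^{1+\alpha},c^\alpha)$. By \cite{An}, the equation
$\partial_t\eta=\cF(\eta)$ then generates a smooth local semiflow on $\cU_\alpha$.
Its solutions are unique in the stated class and depend smoothly on parameters in
the equation. Uniqueness implies that axial symmetry is preserved.

(iv) Smoothness follows from Angenent's parameter trick \cite{An,EP}. Let
$Y_1,\dots,Y_j$ be smooth vector fields that span the tangent spaces of $\Sigma$.
For $m\in\R^j$, let $\Theta_m$ be the time-one flow of $Y_m=\sum m_iY_i$. Then
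$\tilde\eta(t)=\eta(\lambda t)\circ\Theta_{tm}$ solves
$$\partial_t\tilde\eta=\lambda\cF_{tm}(\tilde\eta)+Y_m\tilde\eta,\qquad\tilde\eta(0)=\eta_0 .$$
Here $\cF_m$ is defined like $\cF$, with $X_*\circ\Theta_m$ and $N\circ\Theta_m$ in
place of $X_*$ and $N$. By (i) it is smooth in $(m,\tilde\eta)$. Hence
$\tilde\eta$ is smooth in $(\lambda,m)$ near $(1,0)$, and so $\eta$ is smooth for
$t>0$.

Finally, suppose that $T<\infty$, $\|\eta\|_{1+\alpha}\le\Lambda_0$ and $\inf h>0$.
Then the orbit is relatively compact in $\cU_{\alpha'}$ for
$\alpha'\in(1/2,\alpha)$. So the solution extends beyond $T$ in $\cU_{\alpha'}$. The
extension is smooth, which contradicts the maximality of $T$.\hfill$\square$

\begin{thebibliography}{99}
\bibitem{ADM} G. Acosta, R.G. Dur\'an, M.A. Muschietti, Solutions of the divergence
operator on John domains. \emph{Adv. Math.} 206 (2006), 373--401.
\bibitem{An} S.B. Angenent, Nonlinear analytic semiflows. \emph{Proc. Roy. Soc.
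Edinburgh Sect. A} 115 (1990), 91--107.
\bibitem{Bo} B. Bojarski, Remarks on Sobolev imbedding inequalities. Lecture Notes
in Math. 1351, Springer, 1988, 52--68.
\bibitem{Bu} J.D. Buckmaster, Pointed bubbles in slow viscous flow. \emph{J. Fluid
Mech.} 55 (1972), 385--400.
\bibitem{BWT} J.C. Burton, R. Waldrep, P. Taborek, Scaling and instabilities in
bubble pinch-off. \emph{Phys. Rev. Lett.} 94 (2005), 184502.
\bibitem{CC} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo,
J. G\'omez-Serrano, Splash singularities for the free boundary Navier--Stokes
equations. \emph{Ann. PDE} 5 (2019), article 12.
\bibitem{CS} D. Coutand, S. Shkoller, On the splash singularity for the
free-surface of a Navier--Stokes fluid. \emph{Ann. Inst. H. Poincar\'e Anal. Non
Lin\'eaire} 36 (2019), 475--503.
\bibitem{DG} G. Da Prato, P. Grisvard, \'Equations d'\'evolution abstraites non
lin\'eaires de type parabolique. \emph{Ann. Mat. Pura Appl.} 120 (1979), 329--396.
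\bibitem{Do} P. Doshi, I. Cohen, W.W. Zhang, M. Siegel, P. Howell, O.A. Basaran,
S.R. Nagel, Persistence of memory in drop breakup: the breakdown of universality.
\emph{Science} 302 (2003), 1185--1188.
\bibitem{Eg} J. Eggers, Universal pinching of 3D axisymmetric free-surface flow.
\emph{Phys. Rev. Lett.} 71 (1993), 3458--3460.
\bibitem{EF} J. Eggers, M.A. Fontelos, \emph{Singularities: Formation, Structure,
and Propagation}. Cambridge University Press, 2015.
\bibitem{EP} J. Escher, G. Prokert, Analyticity of solutions to nonlinear
parabolic equations on manifolds and an application to Stokes flow. \emph{J. Math.
Fluid Mech.} 8 (2006), 1--35.
\bibitem{GM} M. Giaquinta, G. Modica, Non linear systems of the type of the
stationary Navier--Stokes system. \emph{J. Reine Angew. Math.} 330 (1982), 173--214.
\bibitem{GG} Y. Giga, Z. Gu, On existence of a collapsed bubble with surface
tension in viscous incompressible fluid. arXiv:2606.31266.
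\bibitem{GP} M. G\"unther, G. Prokert, Existence results for the quasistationary
motion of a free capillary liquid drop. \emph{Z. Anal. Anwendungen} 16 (1997),
311--348.
\bibitem{Jo} P.W. Jones, Quasiconformal mappings and extendability of functions in
Sobolev spaces. \emph{Acta Math.} 147 (1981), 71--88.
\bibitem{LS} J.R. Lister, H.A. Stone, Capillary breakup of a viscous thread
surrounded by another viscous fluid. \emph{Phys. Fluids} 10 (1998), 2758--2764.
\bibitem{Pa} D.T. Papageorgiou, On the breakup of viscous liquid threads.
\emph{Phys. Fluids} 7 (1995), 1529--1544.
\bibitem{PS} J. Pr\"uss, G. Simonett, Analytic solutions for the two-phase
Navier--Stokes equations with surface tension and gravity. In: \emph{Parabolic
Problems}, Progr. Nonlinear Differential Equations Appl. 80, Birkh\"auser, 2011,
507--540.
\bibitem{PSb} J. Pr\"uss, G. Simonett, \emph{Moving Interfaces and Quasilinear
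Parabolic Evolution Equations}. Birkh\"auser, 2016.
\bibitem{Re} M. Renardy, Finite time breakup of viscous filaments. \emph{Z. Angew.
Math. Phys.} 52 (2001), 881--887.
\bibitem{Si} L. Simon, Schauder estimates by scaling. \emph{Calc. Var. Partial
Differential Equations} 5 (1997), 391--407.
\bibitem{So} V.A. Solonnikov, On quasistationary approximation in the problem of
motion of a capillary drop. In: \emph{Topics in Nonlinear Analysis},
Birkh\"auser, 1999, 643--671.
\bibitem{St} E.M. Stein, \emph{Singular Integrals and Differentiability Properties
of Functions}. Princeton University Press, 1970.
\bibitem{SDB} R. Suryo, P. Doshi, O.A. Basaran, Non-self-similar, linear dynamics
during pinch-off of a hollow annular jet. \emph{Phys. Fluids} 16 (2004), 4177--4184.
\bibitem{TV} S. Tanveer, G.L. Vasconcelos, Bubble breakup in two-dimensional Stokes
flow. \emph{Phys. Rev. Lett.} 73 (1994), 2845--2848.
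\end{thebibliography}
\end{document}
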